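\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,textwidth=6.5in,textheight=8.5in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\M}{\overline{M}}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Unrecognizable hyperbolic manifolds, via Dehn fillings}
\author{Claude}
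\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the homeomorphism problem for convex cocompact hyperbolic manifolds is unsolvable in every dimension $n\geq 5$. There is even one such manifold that no algorithm can recognize among those with the same fundamental group.

The proof uses subgroups of an arithmetic lattice to place an unsolvable word problem in the boundary at infinity. A second group is attached along a loop of this boundary, and a Dehn filling wraps the loop so that it spells a word chosen by the filling slope.

The same construction shows that quasiconformal conjugacy of convex cocompact Kleinian groups in $S^d$, and homeomorphism of closed conformally flat $d$-manifolds, are undecidable for every $d\geq 4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The homeomorphism problem in topology, and in negative curvature}

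By a theorem of Markov \cite{Mar}, no algorithm decides whether two closed manifolds of dimension at least $4$ are homeomorphic. By a theorem of Novikov \cite{VKF}, the sphere $S^n$ itself cannot be recognized when $n\geq 5$. Nabutovsky and Weinberger \cite{NW} showed that fixing the fundamental group does not always help.

Negative curvature is a remarkable exception, and this has been one of the main motivations for work on the isomorphism problem. Sela \cite{Sel} combined his isomorphism algorithm with the topological rigidity of Farrell and Jones to decide homeomorphism of closed negatively curved manifolds of dimension at least $5$. Dahmani and Groves \cite{DGr} treated hyperbolic manifolds of finite volume. Dahmani and Guirardel \cite[\S 6.4]{DGu} used Dehn fillings to reach finite volume and pinched negative curvature, in dimension at least $6$.

\subsection{On manifolds of infinite volume}

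In infinite volume, fundamental groups can split over elementary subgroups. On the algebraic side this difficulty has been overcome. The isomorphism problem is solved in \cite{DGr} for all torsion-free hyperbolic groups, and by Dahmani and Touikan \cite{DT} for virtually torsion-free groups that are hyperbolic relative to nilpotent subgroups. It is natural to ask whether the topological classification follows.

The first class to test is that of convex cocompact manifolds of constant curvature $-1$. They have no cusps, they are interiors of compact manifolds, and their fundamental groups are linear and hyperbolic. Homotopy equivalence between them is decidable by \cite{DGr}. In dimension $3$ one also has the algorithmic classification of Haken manifolds \cite{Mat}. In higher dimension the group does not determine the manifold \cite{GLT}, although there are finiteness theorems under additional hypotheses \cite{Bel}. We refer to \cite{Ka2} for a survey.

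We show that no algorithmic classification exists. A hyperbolic $n$-manifold will be given by generators of its group, which are matrices in $SO(n,1)$ with algebraic entries.

\begin{thm}\label{thm:intro}
For every $n\geq 5$ there is a convex cocompact hyperbolic $n$-manifold $M_*$ with the following property. No algorithm can decide, given a convex cocompact hyperbolic $n$-manifold homotopy equivalent to $M_*$, whether it is homeomorphic to $M_*$.
\end{thm}

The usual method, which is to put an unsolvable word problem in the fundamental group, is unavailable here. We use the fundamental group of an end.

\subsection{An example}\label{sec:example}

Let $d=n-1$, and let $F\subset S^d$ be a polyhedron whose fundamental group has unsolvable word problem. Enclose $F$ in a wall made of many small round spheres. Suppose that a convex cocompact group $G$ has all these spheres in its limit set, and has $F$ in its domain of discontinuity. A homotopy in this domain cannot cross the wall, so $\pi_1(F)$ embeds in the fundamental group of a component $Y$ of the boundary at infinity of $\bbH^n/G$.

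Now take a loop $w$ in $F$, a thin solid torus around it, and a second group $H$ whose limit set goes around this solid torus. Let $a$ be a M\"obius transformation that shrinks the solid torus into a small ball near $F$. With suitable choices, the groups
\[ \bk{G,H} \qquad\text{and}\qquad \bk{G,aHa^{-1}} \]
are both convex cocompact and isomorphic to $G*H$. If $w$ is trivial, an isotopy of $Y$ takes one solid torus to the other, and the two manifolds are diffeomorphic. If it is not, we tell them apart by counting free factors in the fundamental groups of their ends.

In this example $H$ depends on $w$, and becomes more complicated as $w$ gets longer. Theorem \ref{thm:intro} requires a way to spell long words with a fixed loop.

\subsection{Dehn fillings, and wrapping}

Let $x$ and $y$ be independent translations of $\R^d$. There are loxodromic elements $x_k$ such that $x_k\to x$ and $x_k^k\to y$. The group $\bk{x_k}$ is a geometric realization of the Dehn filling of $\bk{x,y}$ that imposes the relation $y=x^k$. A fixed loop which travels once in the direction of $y$ therefore travels $k$ times around the filled manifold.

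We shape $G$ so that its translates by $x$ interlock and form a periodic wall. Behind this wall, conjugation by $x$ acts on an element $b$ as conjugation by an element $t$ of a prescribed finitely presented group. After filling, the fixed loop $[yby^{-1},c]$ spells the word $[t^kbt^{-k},c]$. The groups $G$ and $H$ no longer vary, and the only input is the slope $k$.

\subsection{Main results}

For a Kleinian group $\Gamma$ with domain of discontinuity $\Omega(\Gamma)$, write $M(\Gamma)=\bbH^n/\Gamma$ and $\M(\Gamma)=(\bbH^n\cup\Omega(\Gamma))/\Gamma$.

\begin{thm}\label{thm:main}
Let $n\geq 5$, and let $I$ be a recursively enumerable set of positive integers. There exist convex cocompact groups $G,H,\Gamma_*<SO(n,1)$ with entries in a number field, and a computable convergent sequence of rational matrices $x_k\in SO(n,1)$, such that the following holds for all large $k$. The group $\Gamma_k=\bk{x_k,G,H}$ is convex cocompact, both $\Gamma_k$ and $\Gamma_*$ are isomorphic to $\Z*G*H$, and:
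\begin{enumerate}
\item if $k\in I$, then $\M(\Gamma_k)$ is diffeomorphic to $\M(\Gamma_*)$, and the two actions on $S^{n-1}$ are quasiconformally conjugate;
\item if $k\notin I$, then $M(\Gamma_k)$ is not properly homotopy equivalent to $M(\Gamma_*)$, and the two actions on $S^{n-1}$ are not topologically conjugate.
\end{enumerate}
\end{thm}

Taking $I$ non-recursive gives Theorem \ref{thm:intro}. It also gives the same statement for diffeomorphism, for proper homotopy equivalence, and for quasiconformal or topological conjugacy. The boundary at infinity provides a version for closed manifolds.

\begin{thm}\label{thm:flat}
For every $d\geq 4$ there is a closed connected conformally flat $d$-manifold $Y_*$ with the following property. No algorithm can decide, given a triangulation of a closed connected conformally flat $d$-manifold $Y$, whether $Y$ is homeomorphic to $Y_*$. Nor can one decide whether $\pi_1(Y)\cong\pi_1(Y_*)$.
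\end{thm}

If the group is allowed to vary, all the manifolds can be taken to cover a single closed one.

\begin{thm}\label{thm:covers}
Let $n\geq 5$, and let $\Lambda$ be a torsion-free cocompact arithmetic lattice of simplest type in $\mathrm{Isom}^+(\bbH^n)$. No algorithm can decide, given two finite subsets of $\Lambda$ that generate isomorphic convex cocompact subgroups, whether the corresponding covers of $\bbH^n/\Lambda$ are homeomorphic.
\end{thm}

Our method needs $n\geq 5$, and it needs both a free splitting and a domain of discontinuity that is not simply connected. We do not settle the following.

\begin{question}
Is the homeomorphism problem solvable for convex cocompact hyperbolic $4$-manifolds?
\end{question}

\begin{question}
In dimension $n\geq 6$, is it solvable for groups that are one-ended, or whose domain of discontinuity is simply connected?
\end{question}

\subsection{Earlier ideas}

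Attaching a piece along a loop whose triviality is undecidable goes back to Markov. M.~Kapovich \cite{Ka1} built walls of round spheres in $S^4$ from reflection groups, and used them to put arbitrary finitely presented groups inside fundamental groups of conformally flat $4$-manifolds. He suggested arithmetic groups as a substitute in higher dimension. Our walls come from the separability theorem of Bergeron, Haglund and Wise \cite{BHW}, through the virtual combination argument of Gitik \cite{Git} and Baker and Cooper \cite{BC}. Combination along linked regions appears in \cite{BeC}. The sequence $x_k$ is J{\o}rgensen's \cite{Jor}, and wrapping around a filled cusp is the device by which Anderson and Canary \cite{AC} changed the homeomorphism type of a $3$-manifold in an algebraic limit.

\subsection{Organization}

Section \ref{sec:setting} fixes the terminology, and proves the form of Klein's combination theorem that we use. Section \ref{sec:limit} constructs groups whose limit sets contain prescribed spheres. In Section \ref{sec:attach} we compare the two manifolds of the example above. Section \ref{sec:dehn} carries out the wrapping construction, and Section \ref{sec:proofs} contains the proofs of the main results.

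\section{Setting}\label{sec:setting}

\subsection{Convex cocompact groups, and embedded sets}

Throughout, $n\geq 5$ and $d=n-1$. Let $X=\bbH^n\cup S^d$ be the closed ball. We identify $X\setminus\{\infty\}$ with $\R^d\times[0,\infty)$, and for $C\subset\R^d$ we write $\wh C=C\times[0,1]$. All isometries preserve the orientation, and all Kleinian groups are torsion-free.

A Kleinian group $G$ with limit set $L(G)$ acts freely and properly discontinuously on $X\setminus L(G)$. The quotient $\M(G)$ is a smooth manifold with boundary $\Omega(G)/G$, and we denote the projection by $\pi_G$. The group is \emph{convex cocompact} if $\M(G)$ is compact, or equivalently if an orbit in $\bbH^n$ is quasiconvex (see \cite{Bow}). Passing to a subgroup of finite index preserves this property and the limit set.

\begin{defn}
A compact set $K\subset X$ is \emph{$G$-embedded} if it misses $L(G)$ and $\pi_G$ is injective on it. We then identify $K$ with its image in $\M(G)$. The group $G$ is \emph{confined} to a compact set $K\neq X$ if the closure of $X\setminus K$ is $G$-embedded.
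\end{defn}

By proper discontinuity, a $G$-embedded set has a $G$-embedded neighbourhood. If $G$ is confined to $K$, then $L(G)\subset\Int K$, and $g(X\setminus K)\subset K$ for every $g\neq 1$ in $G$.

\begin{lem}\label{lem:rf}
Let $G$ be convex cocompact. Every compact subset of $X\setminus L(G)$ is $G'$-embedded for some subgroup $G'$ of finite index. In particular, if $K\neq X$ is a compact neighbourhood of $L(G)$ in $X$, then some subgroup of finite index is confined to $K$.
\end{lem}

\begin{proof}
The compact set meets only finitely many of its translates, and $G$ is residually finite since it is finitely generated and linear.
\end{proof}

\subsection{Klein combination}

The next statement is classical in substance \cite{Mas}. We include a proof because our sets $K$ will be far from balls.

\begin{prop}\label{prop:klein}
Let $G$ and $H$ be non-trivial convex cocompact groups, and suppose that $H$ is confined to a $G$-embedded set $K$. Let $O$ be an open neighbourhood of $K$ with $G$-embedded closure, and put $K'=X\setminus O$ and $W=O\setminus K$. Then $\Gamma=\bk{G,H}$ is convex cocompact, it is the free product $G*H$, and the projections induce an identification
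\[ \M(\Gamma)=\big(\M(G)\setminus K\big)\cup_W\big(\M(H)\setminus K'\big). \]
\end{prop}

\begin{proof}
Consider the open sets
\[ D_G=X\setminus\big(L(G)\cup GK\big),\qquad D_H=X\setminus\big(L(H)\cup HK'\big). \]
They are invariant under $G$ and $H$ respectively. For non-trivial $g\in G$ and $h\in H$ we have
\[ h(X\setminus K)\subset K\subset O,\qquad gO\subset K'\subset X\setminus K. \]
It follows that $D_G\cap D_H=W$, which is non-empty since $X$ is connected.

Let $\gamma$ be a reduced word of $G*H$ whose last letter is in $H$. By the inclusions above, $\gamma D_G\subset K$ if the first letter is in $H$, and $\gamma D_G\subset gK\subset K'$ if the first letter is $g\in G$. So for an arbitrary $\gamma\in G*H$, the set $\gamma D_G$ can meet $D_G$ only if $\gamma\in G$, and it can meet $D_H$ only if $\gamma\in HG$. Similarly $\gamma D_H$ can meet $D_H$ only if $\gamma\in H$. Thus $\Gamma=G*H$, and every point of the open set $D=\Gamma(D_G\cup D_H)$ has a neighbourhood disjoint from its non-trivial translates. Moreover $D/\Gamma$ is the union of $D_G/G$ and $D_H/H$ glued along $W$.

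This quotient is compact. Indeed, if $O'$ is an open neighbourhood of $K$ with closure in $O$, it is the union of the compact sets $\M(G)\setminus O'$ and $\M(H)\setminus(X\setminus\overline{O'})$. Choose a compact $C\subset D$ with $\Gamma C=D$. In the ball model, $D$ contains a Euclidean $\epsilon$-neighbourhood of $C$ in $X$. Hyperbolic distances dominate Euclidean ones, so by invariance $D\cap\bbH^n$ contains its own hyperbolic $\epsilon$-neighbourhood. Hence $\bbH^n\subset D$.

Therefore $\Gamma$ is discrete and $D$ misses $L(\Gamma)$. The set $D/\Gamma$ is compact and open in the connected manifold $\M(\Gamma)$, so it is all of it.
\end{proof}

\begin{lem}\label{lem:transport}
In the situation of Proposition \ref{prop:klein}, let $f:\M(G)\to\M(G')$ be a diffeomorphism, and let $a$ be an isometry such that $f\circ\pi_G=\pi_{G'}\circ a$ near $K$. Then the restriction of $f$ to $\M(G)\setminus K$ extends to a diffeomorphism
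\[ \M(\bk{G,H})\to\M(\bk{G',aHa^{-1}}). \]
\end{lem}

\begin{proof}
Take $O$ small, and use the map induced by $a$ on $\M(H)\setminus K'$. It agrees with $f$ on $W$.
\end{proof}

\subsection{Counting free factors}

For a finitely generated group $A$, let $\gr(A)$ be the number of factors in a decomposition of $A$ as a free product of non-trivial freely indecomposable groups, infinite cyclic factors included. By the theorems of Grushko and Kurosh, it is well defined and additive under free products. For $\Gamma$ convex cocompact, put
\[ \gr_\partial(\Gamma)=\sum_Y\gr(\pi_1 Y), \]
where $Y$ runs over the components of $\partial\M(\Gamma)$. These components correspond to the ends of $M(\Gamma)$, and their fundamental groups are the fundamental groups at infinity. So $\gr_\partial(\Gamma)$ is an invariant of the proper homotopy type of $M(\Gamma)$. Since $\partial\M(\Gamma)=\Omega(\Gamma)/\Gamma$, it is also invariant under topological conjugacy on $S^d$.

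\subsection{A sequence of words}

\begin{lem}\label{lem:words}
Let $I$ be a recursively enumerable set of positive integers. There is a finitely presented group $Q_0$ with elements $t,b,c$ such that $\bk{t,b}$ is free of rank two, and such that
\[ w_k=[t^kbt^{-k},c] \]
is trivial if $k\in I$, and is a non-trivial element of a subgroup isomorphic to $\Z^2$ if $k\notin I$.
\end{lem}

\begin{proof}
The group $\bk{t,b,c\mid w_k,\ k\in I}$ is an HNN extension of the free group on $t,b$, with stable letter $c$. The elements $t^kbt^{-k}$ freely generate a free group, so by Britton's lemma $w_k$ has infinite order when $k\notin I$. By Higman's theorem \cite{Hig}, this recursively presented group embeds in a finitely presented group $R$. Take $Q_0=R\times\Z$.
\end{proof}

\section{Limit sets of subgroups of an arithmetic lattice}\label{sec:limit}

\subsection{Rational spheres}

Fix a torsion-free cocompact arithmetic lattice $\Lambda$ of simplest type, conjugated so that its matrices have entries in a number field. For instance, one can take a subgroup of finite index in the group of automorphisms of $x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$ over $\Z[\sqrt2]$.

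Call a round $(d-1)$-sphere of $S^d$ \emph{rational} if its stabilizer in $\Lambda$ acts cocompactly on the hyperplane that it bounds. This holds for every hyperplane defined over the field of the quadratic form, so rational spheres are dense among all round spheres. We use the following theorem.

\begin{thm}[Bergeron--Haglund--Wise \cite{BHW}]\label{thm:bhw}
Every convex cocompact subgroup of $\Lambda$ is an intersection of subgroups of finite index in $\Lambda$.
\end{thm}

The next lemma is the combination argument of \cite{Git,BC}, with the limit set kept under control.

\begin{lem}\label{lem:join}
Let $A,B<\Lambda$ be convex cocompact, and let $N\subset S^d$ be an open set containing $L(A)\cup L(B)$. There are subgroups of finite index $A'<A$ and $B'<B$ such that $\bk{A',B'}$ is convex cocompact and has its limit set in $N$.
\end{lem}

\begin{proof}
Let $o$ be the centre of the ball model, write $|g|=d(o,go)$, and put $C=A\cap B$.

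For each $r$, the points within $r$ of both $Ao$ and $Bo$ are at bounded distance from $Co$. Indeed, if $g\in A$ and $h\in B$ satisfy $d(go,ho)\leq 2r$, then $g^{-1}h$ takes one of finitely many values. Choose a pair $(g_0,h_0)$ realizing each value. When $g^{-1}h=g_0^{-1}h_0$ we have $gg_0^{-1}=hh_0^{-1}\in C$, so $go$ is within $|g_0|$ of $Co$. In particular $C$ is convex cocompact.

Suppose that $g\in A$ is shortest in $gC$, let $h\in B$, and let $s$ be the Gromov product $(g^{-1}o\mid ho)_o$. The point of $[o,g^{-1}o]$ at distance $s$ from $o$ is uniformly close to both $Ao$ and $Bo$. It is therefore within a uniform distance $\kappa$ of a point $eo$ with $e\in C$. Then $|g|\leq|ge|\leq|g|-s+\kappa$, so $s\leq\kappa$. The same holds with $A$ and $B$ exchanged.

Given $R$, Theorem \ref{thm:bhw} provides a subgroup $\Lambda'$ of finite index, containing $C$, in which every element outside $C$ satisfies $|g|>R$. Put $A'=A\cap\Lambda'$ and $B'=B\cap\Lambda'$. An element $\gamma$ of $\bk{A',B'}$ outside $A'\cup B'$ is a product $g_1\cdots g_m$ of elements taken alternately in $A'\setminus C$ and $B'\setminus C$. By pushing elements of $C$ to the right, we may assume that $g_j$ is shortest in $g_jC$ for $j<m$.

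The broken geodesic from $o$ through the points $g_1\cdots g_jo$ has sides longer than $R$, and Gromov products at most $\kappa$ at its corners. For $R$ large, the local-to-global principle for quasigeodesics places it within Hausdorff distance $\kappa'$ of $[o,\gamma o]$, where $\kappa'$ depends only on $\kappa$. Since $A'o$ and $B'o$ are quasiconvex, so is the orbit of $\bk{A',B'}$.

Finally, $[o,\gamma o]$ passes within $\kappa'$ of $g_1o$, which is a point of $Ao\cup Bo$ at distance more than $R$ from $o$. So the Euclidean distance from $\gamma o$ to $L(A)\cup L(B)$ tends to $0$ as $R\to\infty$, uniformly in $\gamma$. For $R$ large the limit set lies in $N$.
\end{proof}

\begin{prop}\label{prop:spheres}
Let $\Sigma_1,\dots,\Sigma_m$ be rational spheres contained in an open set $N\subset S^d$. There is a convex cocompact group $G<\Lambda$ which contains a subgroup of finite index in the stabilizer of each $\Sigma_j$, and satisfies
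\[ \Sigma_1\cup\dots\cup\Sigma_m\subset L(G)\subset N. \]
\end{prop}

\begin{proof}
The stabilizer of $\Sigma_j$ is convex cocompact with limit set $\Sigma_j$. Add these stabilizers one at a time, using Lemma \ref{lem:join}.
\end{proof}

\subsection{Rings}

A \emph{solid torus} is a smoothly embedded copy of $S^1\times D^{d-1}$.

\begin{defn}
A \emph{ring} for a solid torus $U\subset\R^d$ is a convex cocompact group that is confined to $\wh U$, and whose limit set contains a loop generating $\pi_1(U)$.
\end{defn}

\begin{lem}\label{lem:ring}
Every solid torus $U\subset\R^d$ has a ring $H<\Lambda$.
\end{lem}

\begin{proof}
Choose closed round balls $B_j\subset\Int U$ of equal radius, centred at distinct points that are cyclically ordered along the core. Take the centres so close that the arc of the core between two consecutive ones lies in the interior of both balls. Consecutive boundary spheres then meet transversally. After a small perturbation the spheres are rational, and these conditions still hold.

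Pick $q_j\in\partial B_j\cap\partial B_{j+1}$, and join $q_{j-1}$ to $q_j$ in $\partial B_j$. The balls are convex, so the resulting loop is homotopic in $U$ to the core. Apply Proposition \ref{prop:spheres} with $N=\Int U$, and then Lemma \ref{lem:rf}.
\end{proof}

\section{Attaching a ring along a loop}\label{sec:attach}

In this section $G$ is a non-trivial convex cocompact group, $H$ is a ring for $U$, and $a$ is an isometry. We assume that:
\begin{itemize}
\item each of $\wh U$ and $a\wh U$ is $G$-embedded;
\item $U$ and $aU$ lie in the same component $Y$ of $\partial\M(G)$;
\item the core of $aU$ is null-homotopic in $Y$.
\end{itemize}
Let $w\in\pi_1(Y)$ represent the core of $U$, and put $\Gamma=\bk{G,H}$ and $\Gamma'=\bk{G,aHa^{-1}}$.

The set $E=S^d\setminus\Int U$ is connected and $H$-embedded. Remove its interior from the component of $\partial\M(H)$ that contains it, and call the result $V$. This is a compact connected manifold with boundary $\partial U\cong S^1\times S^{d-2}$. By Proposition \ref{prop:klein}, $\partial\M(\Gamma)$ and $\partial\M(\Gamma')$ have components
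\[ Y_\Gamma=(Y\setminus\Int U)\cup_{\partial U}V,\qquad Y_{\Gamma'}=(Y\setminus\Int aU)\cup_{\partial U}V, \]
where the second gluing is by $a$. We call them the \emph{principal} components. In both cases the remaining components are the untouched components of $\partial\M(G)$ and $\partial\M(H)$.

\subsection{The case of a trivial loop}

We use the isotopy extension theorem, and the uniqueness of tubular neighbourhoods and of collars, as found in \cite{Hir}.

\begin{prop}\label{prop:trivial}
If $w=1$, there is a diffeomorphism $\M(\Gamma)\to\M(\Gamma')$ that takes $Y_\Gamma$ to $Y_{\Gamma'}$.
\end{prop}

\begin{proof}
Let $\iota:S^1\times D^{d-1}\to\R^d$ parametrize a slightly larger solid torus $U^+$, such that $U^+\times[0,1+\epsilon]$ and its image under $a$ are still $G$-embedded. The cores of $\pi_G\iota$ and $\pi_Ga\iota$ are homotopic embedded circles in a manifold of dimension $d\geq 4$, so they are isotopic \cite{Whi}. By uniqueness of tubular neighbourhoods, an ambient isotopy of $Y$ takes $\pi_G\iota$ to $\pi_Ga\iota\rho$. Here $\rho(\theta,v)=(\theta,R(\theta)v)$ for some loop $R:S^1\to O(d-1)$.

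We check that $\rho$ can be removed. The isotopy lifts to a regular homotopy in $S^d$ from $\iota$ to $ga\iota\rho$, for some $g\in G$. The group of orientation-preserving M\"obius transformations is connected, so $\iota$ and $\iota\rho$ are regularly homotopic in $S^d$. Their derivatives along the core are therefore homotopic loops in the frame bundle of $S^d$, each component of which is homotopy equivalent to $SO(d+1)$. Hence $R$ takes values in $SO(d-1)$ and is trivial in $\pi_1SO(d+1)$. Since $d-1\geq 3$, it is trivial in $\pi_1SO(d-1)$. So we may assume that $\rho$ is the identity.

Extend the ambient isotopy over a collar of $Y$, and let $f$ be the resulting diffeomorphism of $\M(G)$. The embeddings $f\pi_G$ and $\pi_Ga$ of $U^+\times[0,1+\epsilon]$ agree on $U^+\times\{0\}$. By uniqueness of collars, we can modify $f$ relative to the boundary so that they agree near $\wh U$. Lemma \ref{lem:transport} concludes.
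\end{proof}

\subsection{The case of an essential loop}

Put $B=\pi_1(V)$, and let $\mu\in B$ be the image of a generator of $\pi_1(\partial U)\cong\Z$.

\begin{lem}\label{lem:mu}
The element $\mu$ has infinite order. If $B=B_0*B_1$ with $\mu\in B_0$, then $B_0/\ncl{\mu}$ is non-trivial.
\end{lem}

\begin{proof}
Let $\Omega_0$ be the component of $\Omega(H)$ that contains $E$, and let $H_0$ be its stabilizer. Then $\tilde V=\Omega_0\setminus H_0(\Int E)$ is a connected regular cover of $V$ with group $H_0$. It is contained in $U$, and this inclusion gives a homomorphism $\theta:\pi_1(\tilde V)\to\pi_1(U)=\Z$ with $\theta(\mu)=1$. This proves the first assertion.

Suppose that $B_0$ is normally generated by $\mu$. Then $B_0\subset\pi_1(\tilde V)$, so it acts trivially on the $B$-module $\Z[H_0]$. There is therefore a derivation $B\to\Z[H_0]$ equal to $\theta$ on $B_0$ and to $0$ on $B_1$. Since $V$ is compact, it defines a class in
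\[ H^1(V;\Z[H_0])=H^1_c(\tilde V;\Z). \]
This class restricts to a generator of $H^1(\partial U)$, and to zero on every other component of $\partial\tilde V$.

Under Poincar\'e--Lefschetz duality, the restriction $H^1_c(\tilde V)\to H^1_c(\partial\tilde V)$ becomes the boundary map $H_{d-1}(\tilde V,\partial\tilde V)\to H_{d-2}(\partial\tilde V)$. So the meridian sphere $\{\mathrm{pt}\}\times S^{d-2}\subset\partial U$ is null-homologous in $\tilde V$, and hence in $S^d\setminus L(H)$. But it has linking number $\pm1$ with a loop contained in $L(H)$, because $H$ is a ring. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:essential}
If $w$ is a non-trivial element of a subgroup of $\pi_1(Y)$ isomorphic to $\Z^2$, then
\[ \gr(\pi_1Y_\Gamma)<\gr(\pi_1Y_{\Gamma'}),\qquad\text{and hence}\qquad\gr_\partial(\Gamma)<\gr_\partial(\Gamma'). \]
\end{prop}

\begin{proof}
Put $A=\pi_1(Y)$. Removing a solid torus from $Y$ does not change its fundamental group, since the core has codimension at least $3$. By van Kampen's theorem,
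\[ \pi_1Y_\Gamma=A*_{w=\mu}B,\qquad\pi_1Y_{\Gamma'}=A*\big(B/\ncl{\mu}\big). \]
By Kurosh's theorem we can write $A=A_0*A_1$, where $A_0$ is freely indecomposable and contains the given copy of $\Z^2$. Write $B=B_0*B_1$ with $\mu\in B_0$ and $\gr(B_0)$ minimal.

We claim that $A_0*_{w=\mu}B_0$ is freely indecomposable. Consider its action on the Bass--Serre tree of a free product decomposition. The group $A_0$ is freely indecomposable and not cyclic, so it fixes a vertex $v$. The stabilizer of $v$ in $B_0$ is a free factor of $B_0$ containing $\mu$, so it is $B_0$ by minimality. The whole group fixes $v$, which proves the claim.

Consequently
\[ \gr(\pi_1Y_\Gamma)=\gr(A)+\gr(B_1),\qquad\gr(\pi_1Y_{\Gamma'})=\gr(A)+\gr\big(B_0/\ncl{\mu}\big)+\gr(B_1), \]
and Lemma \ref{lem:mu} gives the strict inequality.
\end{proof}

\section{Spelling words by Dehn filling}\label{sec:dehn}

Fix $I$, and let $Q_0,t,b,c,w_k$ be as in Lemma \ref{lem:words}. We now arrange the situation of Section \ref{sec:attach} with a fixed ring, and with $w=w_k$.

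\subsection{Cyclic groups close to a cusp of rank two}

We use coordinates $(u,v,s)\in\bbC\times\R^{d-2}\times[0,\infty)$. Let $x$ and $y$ be the translations $u\mapsto u+1$ and $u\mapsto u+4i$, and let $\bbE=\R^d/\bk{x,y}$.

For $\zeta\in\bbC\setminus\R$, put $\tau=2\pi i/\zeta$, and define
\begin{align*}
x_\zeta(u,v,s)&=\big(e^\tau u+1,\ |e^\tau|v,\ |e^\tau|s\big),\\
\Phi_\zeta(u,v,s)&=\Big(\frac{e^{\tau u}-1}{e^\tau-1},\ |e^{\tau u}|v,\ |e^{\tau u}|s\Big).
\end{align*}
The isometry $x_\zeta$ is loxodromic, and $\Phi_\zeta\circ x=x_\zeta\circ\Phi_\zeta$. The map $\Phi_\zeta$ is a local diffeomorphism whose image misses the fixed points of $x_\zeta$. It identifies two points exactly when they differ by a multiple of $(\zeta,0,0)$. It therefore induces an embedding
\begin{equation}\label{eq:embed}
\big(\R^d/(\Z+\zeta\Z)\big)\times[0,\infty)\longrightarrow\M(\bk{x_\zeta}).
\end{equation}
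As $|\zeta|\to\infty$, the map $\Phi_\zeta$ tends to the identity uniformly on compact sets.

The filling that we want is $\zeta=k-4i$, which we perturb to obtain rational matrices. Compute an element of $\Q(i)$ with rational modulus that is within $k^{-3}$ of $\exp(2\pi i/(k-4i))$. For $k$ large it equals $\exp(2\pi i/\zeta_k)$, with $\zeta_k=k-4i+O(1/k)$. We abbreviate $x_{\zeta_k}$ to $x_k$. Its matrix in $SO(n,1)$ is rational, and $x_k\to x$.

Let $m_k$ be the real linear map of the coordinate $u$ that fixes $1$ and sends $4i$ to $k-\zeta_k$. The map $\Psi_k=\Phi_{\zeta_k}\circ m_k$ tends to the identity uniformly on compact sets, and satisfies
\begin{equation}\label{eq:wrap}
\Psi_k\circ x=x_k\circ\Psi_k,\qquad\Psi_k\circ y=x_k^k\circ\Psi_k.
\end{equation}
It induces an embedding of $\bbE\times[0,\infty)$ in $\M(\bk{x_k})$, which we also denote by $\Psi_k$.

\begin{lem}\label{lem:approx}
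Let $C$ be a compact subset of $\R^d\times[0,\infty)$.
\begin{enumerate}
\item If $O$ is a neighbourhood of $C$, then $C\subset\Phi_\zeta(O)$ for $|\zeta|$ large, and $C\subset\Psi_k(O)$ for $k$ large.
\item If $C$ injects modulo $\bk{x,y}$, then it is $\bk{x_k}$-embedded for $k$ large.
\item If $C$ lies in $\{|\im u|<3/2\}$ and injects modulo $\bk{x}$, then there is $R$ such that $C$ is $\bk{x_\zeta}$-embedded for all $\zeta$ in $\mathcal D_R=\{\im\zeta\leq-3,\ |\zeta|\geq R\}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $|\zeta|$ large, the principal logarithm gives a right inverse of $\Phi_\zeta$ on $C$, with first coordinate $\tau^{-1}\log(1+(e^\tau-1)u)$. It tends to the identity, which proves (1). In case (2), choose $O$ that injects modulo $\bk{x,y}$. In case (3), choose $O$ in the slab that injects modulo $\bk{x}$; it then injects modulo $\Z+\zeta\Z$ whenever $\im\zeta\leq-3$. Both assertions follow from (1) and \eqref{eq:embed}.
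\end{proof}

\subsection{A polyhedron in a solid torus}

Let $\tilde T\subset\R^d$ be the cylinder $\{(\im u)^2+|v|^2\leq1\}$. Its quotient $T=\tilde T/\bk{x}$ is a solid torus embedded in $\bbE$. Choose a rational unit vector $v_0$, and take $p=(0,v_0)\in\partial T$ as base point. Let $\xi$ and $\eta$ be the loops of $\bbE$ given by the segments $[p,xp]$ and $[p,yp]$. The first lies in $\partial T$, and the second misses $\Int T$.

Consider the HNN extension
\[ Q=\bk{\,Q_0,\xi\mid\xi t\xi^{-1}=t,\ \xi b\xi^{-1}=tbt^{-1}\,}. \]
It contains $Q_0$, and $[\xi^kb\xi^{-k},c]=w_k$ in $Q$.

The wall has to be built from disjoint translates of one compact set. So we need a polyhedron which carries $Q$ and also cuts across $T$. A meridian disc would kill $t$ and $b$, and we add two handles to it to prevent this.

\begin{lem}\label{lem:polyhedron}
There is a compact connected polyhedron $Z\subset T$, containing $\partial T$, such that:
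\begin{enumerate}
\item $Q$ embeds in $\pi_1(Z,p)$, with the stable letter sent to the loop $\xi$;
\item some bounded open set $O_0\subset\R^d$ projects homeomorphically onto $T\setminus Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Start from the disc $\tilde T\cap\{\operatorname{Re}u=0\}$. Perform ambient surgery on it along two small unknotted arcs in $\Int\tilde T$, one on each side. The result is a properly embedded hypersurface $S$, with boundary a $(d-2)$-sphere through $p$. Since $\dim S\geq3$, the group $\pi_1(S)$ is free on two loops $\alpha,\beta$ that run over the handles. The loop running over a handle bounds a disc under the arch of that handle. So $\alpha$ is null-homotopic on one side of $S$, and $\beta$ on the other.

Let $C$ be the compact region of $\tilde T$ between $S$ and $xS$. Each of $\pi_1(S)$ and $\pi_1(xS)$ has cyclic image in $\pi_1(C)$. Choose two loops in the commutator subgroup of $\pi_1(S,p)$ that generate a free group of rank two, and call them $t$ and $b$. These loops, and their translates by $x$, are null-homotopic in $C$.

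Take a finite presentation of $Q_0$ whose generators include $t$ and $b$. For each other generator, attach to $\partial C$ a small loop at $p$ that is null-homotopic in $C$, these loops being disjoint and in $\Int C$ away from $p$. Each relator of $Q$ now defines a loop in $C$, in which $\xi$ is read as the segment $[p,xp]$, and a letter between $\xi$ and $\xi^{-1}$ is read in $xS$. All these loops are null-homotopic in $C$.

Attach a $2$-cell along each of them. Map these cells to $C$ piecewise linearly and in general position, with their interiors in $\Int C$. Since $d\geq4$, the resulting map of complexes is injective outside a finite set. Let $Z$ be the image in $T$ of $\partial C$ and of all the attached cells.

The union of $\partial T$ and $S$ has fundamental group $\bk{\xi}*\bk{\alpha,\beta}$, because $\partial S$ is simply connected. Attaching the cells abstractly turns this group into the amalgam $Q*_{\bk{t,b}}\bk{\alpha,\beta}$, and identifying finitely many points only adds a free factor. This gives (1). For (2), take $O_0$ to be the complement of the cells in $\Int C$.
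\end{proof}

\subsection{The two fixed groups}\label{sec:choices}

None of the following choices depends on $k$.

\subsubsection{The wall}
Choose an open neighbourhood of $Z$ in $T$ that retracts onto $Z$. Its complement in $T$ is a compact set $J$, which we regard as a subset of $O_0$. Cover $J$ by finitely many open round balls $B_j$, with rational boundaries and with closures in $O_0$. Let $K_0\subset O_0$ be a compact semialgebraic neighbourhood of these closures, and put $K=\wh{K_0}$. By Proposition \ref{prop:spheres} and Lemma \ref{lem:rf}, there is a convex cocompact group $G<\Lambda$, confined to $K$, whose limit set contains every $\partial B_j$.

\subsubsection{The ring}
Represent $b$ and $c$ by loops of $Z$. The loop $[\eta b\eta^{-1},c]$ lies in $\bbE\setminus K_0$, and is homotopic there to a smooth embedded loop. Being a commutator, this loop lifts to a closed curve $\gamma$ in $\R^d$. Let $U$ be a solid torus with core $\gamma$, so thin that $U$ and $K_0$ are disjoint and their union injects in $\bbE$. After approximating $\gamma$ by a trigonometric polynomial, we may take $U$ semialgebraic. Let $H<\Lambda$ be a ring for $U$.

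\subsubsection{The contraction}
Let $D\subset X$ be a small closed half-ball centred at $p$ and disjoint from $K$, such that $K\cup D$ lies in $\{|\im u|<3/2\}$ and injects modulo $\bk{x}$. Let $a$ be a rational homothety with $a\wh U\subset D$.

\begin{prop}\label{prop:spell}
For all large $k$, the group $G_k=\bk{x_k,G}$ is convex cocompact and isomorphic to $\Z*G$, and $G_k,H,a$ satisfy the assumptions of Section \ref{sec:attach}. If $Y$ is the component of $\partial\M(G_k)$ containing $U$, there is an embedding $Q\hookrightarrow\pi_1(Y)$ under which $w_k$ represents the core of $U$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:approx}, both $K\sqcup\wh U$ and $K\sqcup D$ are $\bk{x_k}$-embedded for $k$ large. By Proposition \ref{prop:klein}, the group $G_k=\bk{x_k}*G$ is convex cocompact, and $\M(G_k)$ contains $\M(\bk{x_k})\setminus K$. So $\wh U$ and $D$ are $G_k$-embedded.

Write $N_k=\partial\M(\bk{x_k})\cong S^1\times S^{d-1}$, and put
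\[ Z_k=\Psi_k(Z)\cup\big(N_k\setminus\Psi_k(\Int T)\big). \]
The second piece is the complement of a solid torus, so its fundamental group is $\pi_1(N_k)=\bk{x_k}$. It meets the first piece in $\Psi_k(\partial T)$, whose fundamental group maps isomorphically onto $\bk{x_k}$. Hence $\pi_1(Z_k)=\pi_1(Z)$. By \eqref{eq:wrap}, the loop $\Psi_k(\eta)$ represents $\xi^k$ in this group. So the image under $\Psi_k$ of the loop $[\eta b\eta^{-1},c]$ represents $w_k$.

Let $O_1\subset O_0$ be a neighbourhood of $K_0$ whose image in $\bbE$ misses the homotopy chosen between this loop and $\gamma$. For $k$ large we have
\[ K_0\subset\Psi_k(O_1),\qquad\Psi_k(J)\subset\bigcup_jB_j, \]
and $\Psi_k(\gamma)$ is homotopic to $\gamma$ in $U$. Thus $Z_k$ lies in $N_k\setminus K_0\subset\partial\M(G_k)$, and the core of $U$ is homotopic in $N_k\setminus K_0$ to a loop of $Z_k$ representing $w_k$. In particular $Z_k\subset Y$. The ball $D\cap\R^d$ contains the point $p=\Psi_k(p)$ of $Z_k$, and it contains $aU$. So $aU$ also lies in $Y$, with null-homotopic core.

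It remains to show that $\pi_1(Z_k)\to\pi_1(Y)$ is injective. Let $\tilde Y$ be the component of the open set $\Omega(G_k)/\bk{x_k}\subset N_k$ that contains $Z_k$. It is a covering space of $Y$. It misses the spheres $\partial B_j$, which lie in the limit set, and it contains points outside $K_0$. Being connected, it misses the balls $B_j$. Therefore
\[ Z_k\subset\tilde Y\subset N_k\setminus\Psi_k(J). \]
By the choice of $J$, the last set retracts onto $Z_k$. So $\pi_1(Z_k)$ injects in $\pi_1(\tilde Y)$, and hence in $\pi_1(Y)$.
\end{proof}

\subsection{The comparison manifold}

Put $\Gamma_k=\bk{G_k,H}$ and $\Gamma'_k=\bk{G_k,aHa^{-1}}$.

\begin{prop}\label{prop:constant}
For all large $k$ and $l$, there is a diffeomorphism $\M(\Gamma'_k)\to\M(\Gamma'_l)$ that matches the principal components.
\end{prop}

\begin{proof}
By Lemma \ref{lem:approx}(3), there is $R$ such that a fixed compact neighbourhood of $K\cup D$ is $\bk{x_\zeta}$-embedded for every $\zeta\in\mathcal D_R$. This region is path connected, and contains $\zeta_k$ and $\zeta_l$ when $k$ and $l$ are large.

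Over a smooth path from $\zeta_k$ to $\zeta_l$, the compact manifolds $\M(\bk{x_\zeta})$ form a smooth bundle. Trivialize it. The projections of our neighbourhood then form an isotopy of embeddings in a fixed manifold. By isotopy extension, there is a diffeomorphism $\M(\bk{x_k})\to\M(\bk{x_l})$ that commutes with the projections near $K\cup D$. Now apply Lemma \ref{lem:transport} twice, with the identity as isometry: first to add $G$, and then to add $aHa^{-1}$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The unrecognizable manifold}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $k_0$ beyond which Propositions \ref{prop:spell} and \ref{prop:constant} hold, and put $\Gamma_*=\Gamma'_{k_0}$. Let $k\geq k_0$. By Proposition \ref{prop:klein}, the groups $\Gamma_k$ and $\Gamma_*$ are convex cocompact and isomorphic to $\Z*G*H$.

Suppose that $k\in I$. Then $w_k=1$, and Propositions \ref{prop:spell}, \ref{prop:trivial} and \ref{prop:constant} give diffeomorphisms
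\[ \M(\Gamma_k)\cong\M(\Gamma'_k)\cong\M(\Gamma_*). \]
On each of these compact manifolds, the hyperbolic metric is a smooth metric divided by the square of a defining function for the boundary. So a diffeomorphism between them is bi-Lipschitz on the interiors. It lifts to an equivariant bi-Lipschitz map of $\bbH^n$, whose extension to $S^d$ is a quasiconformal conjugacy.

Suppose that $k\notin I$. Then $w_k$ is a non-trivial element of a copy of $\Z^2$ in $Q$. By Propositions \ref{prop:spell}, \ref{prop:essential} and \ref{prop:constant},
\[ \gr_\partial(\Gamma_k)<\gr_\partial(\Gamma'_k)=\gr_\partial(\Gamma_*). \]
This rules out both a proper homotopy equivalence and a topological conjugacy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Take $I$ non-recursive, and let $M_*=M(\Gamma_*)$. The generators of $G$ and $H$, and the integer $k_0$, are a finite amount of data. So generators of $\Gamma_k$ are computable from $k$. The manifolds $M(\Gamma_k)$ and $M_*$ are aspherical with isomorphic fundamental groups, hence homotopy equivalent. An algorithm recognizing $M_*$ would decide, for all $k\geq k_0$, whether $k\in I$.
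\end{proof}

\subsection{Closed conformally flat manifolds}

We use Tarski's decision procedure, and the algorithmic triangulation of compact semialgebraic sets; see \cite{BPR}. All semialgebraic sets are defined over the real algebraic numbers.

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Take $n=d+1$ and $I$ non-recursive. Let $Y_k$ and $Y_*$ be the principal components for $\Gamma_k$ and $\Gamma_*$. They are closed, connected and conformally flat. For $k\geq k_0$, the propositions just used show that they are diffeomorphic if $k\in I$, and that their fundamental groups are not isomorphic if $k\notin I$.

We must compute a triangulation of $Y_k$. The manifold $\partial\M(\Gamma_k)$ is obtained from $N_k$ by removing the fixed sets $K_0$ and $U$, and gluing two fixed pieces along fixed open sets, which we may take semialgebraic. The manifold $N_k$ is covered by two spherical shells about the finite fixed point of $x_k$, with transition maps that are powers of $x_k$. The two pieces have fixed finite semialgebraic atlases, with transition maps in $G$ and in $H$. So we can compute a finite atlas of $\partial\M(\Gamma_k)$ whose charts $\phi_j$ have bounded semialgebraic images $O_j\subset\R^d$, and whose transition maps are semialgebraic.

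Let $\delta_j(z)$ be the distance from $\phi_j(z)$ to $\R^d\setminus O_j$. Extend $\delta_j$ and $\delta_j\phi_j$ by zero outside the domain of $\phi_j$. The map $z\mapsto(\delta_j(z),\delta_j(z)\phi_j(z))_j$ is a continuous injection, and its image is a computable compact semialgebraic set. Triangulate it, and keep the component that contains a chosen point of $\partial U$.
\end{proof}

\subsection{Covers of a closed manifold}

Here we return to the example of Section \ref{sec:example}. The ring now varies, so it has to be found by an algorithm.

\begin{lem}\label{lem:findring}
There is an algorithm which, given a solid torus $U\subset\R^d$ that is a metric tube around an embedded trigonometric polynomial curve with rational data, produces generators of a ring $H<\Lambda$ for $U$.
\end{lem}

\begin{proof}
The conditions on the balls in the proof of Lemma \ref{lem:ring} are open and semialgebraic. So by enumeration we find such balls, bounded by spheres defined over the field of the quadratic form. That proof shows that some subgroup $H<\Lambda$ has the three properties below. Any subgroup having them is a ring. We show that each can be certified when it holds, so that a parallel search through the finite subsets of $\Lambda$ terminates.

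\emph{$H$ is convex cocompact.} A procedure of I.~Kapovich \cite{IKa} halts exactly when a given finitely generated subgroup of a hyperbolic group is quasiconvex, and returns a bound on its distortion. From this we get a quasiconvexity constant $\kappa$ for the orbit $Ho$, and we can list the elements of $H$ moving $o$ by at most any given amount.

\emph{The stabilizer in $H$ of each sphere acts cocompactly on the hyperplane $P$ that it bounds.} A certificate is a point $z_0\in P$, and finitely many elements $h\in H$ preserving $P$, such that the inequalities $d(z,z_0)\leq d(z,hz_0)$ define a bounded subset of $P$.

\emph{The closure $C$ of $X\setminus\wh U$ is $H$-embedded.} For $h\neq1$, let $P_h$ be the closure in $X$ of the half-space of points nearer to $ho$ than to $o$. Then $h(X\setminus P_{h^{-1}})\subset P_h$. If $|h|\geq2R$, the point of $[o,ho]$ at distance $R$ from $o$ is within $\kappa$ of the finite set
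\[ A_R=\{h'o\mid h'\in H,\ R-\kappa\leq|h'|\leq R+\kappa\}. \]
So in the ball model $P_h$ lies within a computable Euclidean distance $\epsilon(R)$ of $A_R$, where $\epsilon(R)\to0$. Search for $R$ such that $C$ is at distance more than $\epsilon(R)$ from $A_R$. This succeeds if $C$ misses $L(H)$. When it succeeds, $C$ does miss $L(H)$, and $hC\cap C=\emptyset$ whenever $|h|\geq2R$. The finitely many remaining elements are tested by Tarski's procedure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
Take $I$ non-recursive. Let $F\subset\R^d$ be the image of a presentation complex of $Q_0$ under a piecewise linear map in general position, with rational vertices. Since $d\geq4$, the group $\pi_1(F)$ is the free product of $Q_0$ and a free group. Let $N\subset\R^d$ be an open neighbourhood of $F$ that retracts onto it.

Cover $S^d\setminus N$ by finitely many open round balls, with rational boundaries and with closures missing $F$. Proposition \ref{prop:spheres} gives a convex cocompact group $G<\Lambda$ whose limit set contains these spheres and misses $F$. The component $\Omega_0$ of $\Omega(G)$ containing $F$ misses the balls, so it lies in $N$. Hence $Q_0$ embeds in $\pi_1(\Omega_0)$.

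Let $F^+$ be a compact connected neighbourhood of $F$ in $\Omega_0$. By Lemma \ref{lem:rf}, we may assume that $\wh{F^+}$ is $G$-embedded. The component $Y$ of $\partial\M(G)$ containing $F^+$ is covered by $\Omega_0$, so $Q_0$ embeds in $\pi_1(Y)$. Choose an element of $\Lambda$ with attracting fixed point in $\Int F^+$ and repelling fixed point outside $F^+$. A large power $a$ of it maps $\wh{F^+}$ into a half-ball contained in $\wh{F^+}$.

Given $k$, find by enumeration a solid torus $U_k\subset F^+$, of the kind accepted by Lemma \ref{lem:findring}, whose core is so close to a polygonal loop representing $w_k$ that the two are homotopic in $F^+$. Compute a ring $H_k<\Lambda$ for $U_k$. By Proposition \ref{prop:klein}, the subgroups $\bk{G,H_k}$ and $\bk{G,aH_ka^{-1}}$ of $\Lambda$ are convex cocompact and isomorphic. By Propositions \ref{prop:trivial} and \ref{prop:essential}, the corresponding covers are homeomorphic if and only if $k\in I$.
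\end{proof}

\end{document}
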